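\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\bR{\mathbb R}\def\bE{\mathbb E}\def\bL{\mathbb L}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cQ{\mathcal Q}
\def\cR{\mathcal R}\def\cT{\mathcal T}\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cW{\mathcal W}
\def\ph{\varphi}\def\eps{\varepsilon}\def\bx{\mathbf x}\def\fh{\mathfrak h}\def\fa{\mathfrak a}
\def\Ve{V_{\rm ext}}\def\GP{{\rm GP}}\def\tr{\operatorname{tr}}\def\Re{\operatorname{Re}}
\newcommand{\wick}[1]{{:}\langle X,#1X\rangle{:}}

\begin{document}
\title{Sharp Bose--Einstein Condensation for Trapped Bosons\\ with Arbitrary Repulsive Interactions}
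\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ bosons in $\bR^3$, confined by a locally bounded external potential, in the Gross--Pitaevskii regime. We prove Bose--Einstein condensation with optimal rate for every repulsive interaction with finite scattering length, hard spheres included, and we find the threshold for the constant in the coercivity estimate. In the same generality, we show that the number of excitations in the ground state, the order one term of the energy and the low-lying spectrum converge to the values predicted by Bogoliubov theory.
\end{abstract}

\section{Introduction and Main Results}

A trapped gas of $N$ bosons in the Gross--Pitaevskii regime is described by the Hamiltonian
\begin{equation}\label{eq:H}
H_N=\sum_{j=1}^N\big[-\Delta_{x_j}+\Ve(x_j)\big]+\sum_{i<j}N^2V(N(x_i-x_j)).
\end{equation}
We allow the interaction $V\ge0$ to take the value $+\infty$. Accordingly, $H_N$ is defined through its quadratic form, on the permutation symmetric functions in $H^1(\bR^{3N})$ with finite potential energy. Operator inequalities are understood on this domain. We write $E_N=E_N^{(0)}\le E_N^{(1)}\le\dots$ for the eigenvalues.

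The scattering length $\fa$ of $V$ is given by
\begin{equation}\label{eq:scat}
g:=4\pi\fa=\inf_{\omega\in\dot H^1(\bR^3)}\int\Big(|\nabla\omega|^2+\frac12V(1-\omega)^2\Big).
\end{equation}
If $\fa<\infty$, there is a unique minimizer $\omega$, and $\gamma=-\Delta\omega$ is a positive measure of mass $g$. With $f=1-\omega$, we have $\gamma=\frac12Vf$ on open sets where $V$ is locally integrable (see Appendix~\ref{app}). The Gross--Pitaevskii functional
\[
\cE_\GP(\psi)=\int\big(|\nabla\psi|^2+\Ve|\psi|^2+g|\psi|^4\big),\qquad\|\psi\|=1,
\]
has a unique positive minimizer $\ph$ \cite{LSY}. We denote its energy by $E^\GP$ and set $\rho=\ph^2$. The operator
\[
h=-\Delta+\Ve+2g\rho-\mu,\qquad \mu=E^\GP+g\|\rho\|^2,
\]
is non-negative, has compact resolvent, and its kernel is spanned by $\ph$. Let $\lambda_*>0$ be its spectral gap.

The limit $E_N/N\to E^\GP$ was established in \cite{LSY}, and condensation in $\ph$ in \cite{LS1}; see also \cite{LS2,NRS}. That the number of excitations stays bounded was shown on the torus in \cite{BBCS1,BBCS2}, and in a trap, for small $\fa$, in \cite{NNRT}. Brennecke, Schlein and Schraven \cite{BSS1} removed the smallness condition. They proved that
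\begin{equation}\label{eq:BSS}
H_N\ge NE^\GP+C^{-1}\sum_{j=1}^N\big(1-|\ph\rangle\langle\ph|_j\big)-C
\end{equation}
for radial, compactly supported $V\in L^3$ and for $\Ve\in C^3$ subject to growth conditions. Bogoliubov theory, verified on the torus in \cite{BBCS3}, was then extended to traps in \cite{BSS2,NT}. The weakest assumptions are those of Nam and Triay \cite{NT}, where $V\in L^1$ is radial and compactly supported and $\Ve$ grows at most exponentially. Exponential bounds on the number of excitations are in \cite{BBR}. On the torus, \cite{RT} treats non-radial $V\in L^1$ with $\int_{|x|>R}V=O(R^{-1-\eps})$.

These results on the optimal rate and on the spectrum require an integrable interaction. Nam and Triay state the expectation that their theorem holds for every $V\geq0$ with finite scattering length. For the homogeneous hard-sphere gas, one knows quantitative condensation in periodic boxes \cite{F}, a second order upper bound in the Gross--Pitaevskii regime \cite{BCOPS}, and the Lee--Huang--Yang formula \cite{FS,BBCOS}. The recent preprints \cite{O1,O2} address its condensation and depletion in the thermodynamic limit. For hard spheres in a trap we are not aware of results beyond the leading order.

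In this paper we assume only that
\begin{equation}\label{eq:ass}
\begin{split}
(1)\;&V:\bR^3\to[0,\infty]\text{ is measurable and even, and }0<\fa<\infty,\\
(2)\;&0\le\Ve\in L^\infty_{\rm loc}(\bR^3)\text{ and }\Ve(x)\to\infty\text{ as }|x|\to\infty.
\end{split}
\end{equation}
A slowly decaying $V$ shifts the energy by more than $O(1)$. To account for this, let $\gamma_N=N^3\gamma(N\cdot)$, which again has mass $g$, and let $\ph_N\ge0$ be a normalized minimizer of
\[
\cE_{\GP,N}(\psi)=\int\big(|\nabla\psi|^2+\Ve|\psi|^2+(\gamma_N*|\psi|^2)|\psi|^2\big).
\]
We call its energy $E_N^\GP$. Then $\ph_N\to\ph$ and $E_N^\GP\to E^\GP$. The number of excitations is
\[
\cN_+=\sum_{j=1}^N\big(1-|\ph_N\rangle\langle\ph_N|_j\big).
\]

\begin{theorem}\label{thm:1}
Assume \eqref{eq:ass}. For every $0\le\lambda<\lambda_*$ there is $C>0$ such that, for all large $N$, we have $E_N\le NE_N^\GP+C$ and
\begin{equation}\label{eq:main}
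H_N\ge NE_N^\GP+\lambda\,\cN_+-C.
\end{equation}
For $\lambda>\lambda_*$, there is no $C$ for which \eqref{eq:main} holds for all large $N$.
\end{theorem}

In particular, a state with energy at most $E_N+K$ has at most $C(K+1)$ excitations on average. To give the exact asymptotics, we define on $\fh=\{\ph\}^\perp$ the operators
\[
E=\big(h^{1/2}(h+16\pi\fa\ph^2)h^{1/2}\big)^{1/2},\qquad A=h^{-1/2}Eh^{-1/2}.
\]
Let $\eps_j$ be the eigenvalues of $E$. Let $0=\Sigma_0<\Sigma_1\le\dots$ be the finite sums $\sum_jn_j\eps_j$ with $n_j\in\{0,1,\dots\}$, listed with multiplicity.

\begin{theorem}\label{thm:2}
Assume \eqref{eq:ass}. There is a constant $E_{\rm Bog}$, given in \eqref{eq:Ebog} and depending only on $\fa$ and $\Ve$, such that for every $k\geq 0$
\[
\lim_{N\to\infty}\big(E_N^{(k)}-NE_N^\GP\big)=E_{\rm Bog}+\Sigma_k.
\]
If $\|\Psi_N\|=1$ and $\langle\Psi_N,H_N\Psi_N\rangle-E_N\to0$, then
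\[
\lim_{N\to\infty}\langle\Psi_N,\cN_+\Psi_N\rangle=\frac14\tr_\fh\big(A+A^{-1}-2\big)\in(0,\infty).
\]
\end{theorem}

We can also say exactly when the usual functional suffices.

\begin{cor}\label{cor}
Theorem~\ref{thm:1} holds with $E^\GP,\ph$ in place of $E^\GP_N,\ph_N$ if and only if $\gamma(|x|>R)=O(1/R)$ as $R\to\infty$. Theorem~\ref{thm:2} holds with this replacement if and only if $\gamma(|x|>R)=o(1/R)$.
\end{cor}

The two conditions follow from the corresponding bounds on $\int_{|x|>R}V$. Thus \eqref{eq:BSS} holds for every compactly supported $V$, with any constant below $\lambda_*$ in front of the sum.

\medskip
{\it Remark:} Theorem~\ref{thm:2} confirms the expectation of \cite{NT} for each fixed eigenvalue. Unlike \cite{BSS2,NT}, it gives no rate of convergence. We also leave open whether \eqref{eq:main} holds at $\lambda=\lambda_*$.

\medskip
{\it Remark:} The proof uses no unitary renormalization and no a priori condensation. As in \cite{D,LY,LS1}, we regard one particle as moving among fixed scatterers. We then complete a square, in the spirit of \cite{BFS,NNRT,B,BBCO}, but in the variable of this single particle. The interaction then survives only in a non-negative term and through $\gamma$. The way the scatterers act on the excited part of the wave function is the ``strange term'' of homogenization theory \cite{CM}. For upper bounds we use Jastrow states, as in \cite{BCOPS}, together with the limit theory of symmetric statistics \cite{DM}.

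\section{Excitation Energy}\label{sec:2}

All forms below are real, so we may work with real wave functions. Throughout, $N$ is large, and constants do not depend on $N$ or on the wave function. We set
\[
\cE(\Psi)=\langle\Psi,(H_N-NE_N^\GP)\Psi\rangle,\qquad\cN_+(\Psi)=\langle\Psi,\cN_+\Psi\rangle.
\]
Let $\rho_N=\ph_N^2$, $W_N=\gamma_N*\rho_N$, $\langle\phi\rangle=\int\rho_N\phi$, $P=|\ph_N\rangle\langle\ph_N|$ and $Q=1-P$. The equation for $\ph_N$ is $h_N\ph_N=0$, where
\[
h_N=1-\Delta+Z_N,\qquad Z_N=\Ve+2W_N-E_N^\GP-\langle W_N\rangle-1.
\]
We also write $h=1-\Delta+Z$. By Lemma~\ref{lm:GP}, $\ph_N\to\ph$ in $C_0(\bR^3)$ and in the form norm of $h$. Moreover $W_N\to g\rho$ and $Z_N-Z\to0$ uniformly.

Let $G(x)=1/(4\pi|x|)$, and let $Y$ denote both $(1-\Delta)^{-1}$ and its kernel $e^{-|x|}G(x)$. Put $v=N^2V(N\cdot)$, $\omega_N=\omega(N\cdot)$ and $f_N=1-\omega_N$. Then $N\omega_N=G*\gamma_N$. By Appendix~\ref{app}, the identity of measures
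\begin{equation}\label{eq:EL}
\tfrac12vf_N\psi\,dx=N^{-1}\psi\,d\gamma_N
\end{equation}
holds for $\psi=f_N$ and for all $\psi\in H^1$ with $\int v\psi^2<\infty$.

We single out the variable $x=x_1$ and write $\bx=(x_2,\dots,x_N)$, $n=N-1$ and
\[
\nu=\frac1N\sum_{j\ge2}\delta_{x_j},\qquad\sigma=\nu-\frac nN\rho_N,\qquad\zeta=\sqrt N\sigma.
\]
The same objects built from all $N$ particles are $\bar\nu$, $\bar\sigma=\bar\nu-\rho_N$ and $\bar\zeta$. For a kernel $k(y,y')$, let $k^\circ$ be the kernel centered in both variables with respect to $\rho_N$, and set
\[
\cU[k]=\frac1N\sum_{\substack{j,l\ge2\\ j\ne l}}k^\circ(x_j,x_l),\qquad
\|k\|_*=\inf\big\{\|k_0\|_{3/2}+\|k_0\|_2:\ |k(y,y')|\le k_0(y-y')\big\}.
\]
For a symmetric function $\psi$ of $n$ or $N$ particles, we define
\[
\cV(\psi)=N\sup_{\varpi\ge0,\ \|\varpi\|_{3/2}\le1}\int\varpi(x_2-x_3)|Q_2Q_3\psi|^2,\qquad\cM(\psi)=\|\psi\|^2+\cN_+(\psi)+\cV(\psi).
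\]
By Sobolev's inequality, $\cV$ is finite on $H^1$.

\begin{lemma}\label{lm:bds}
Let $\psi,\psi'$ be symmetric functions of $\bx$, and let $\phi$ be a function on $\bR^3$ with values in a Hilbert space. Then
\begin{align}
\|\zeta(\phi)\psi\|^2&\le C\langle|\phi|^2\rangle\big(\|\psi\|^2+\cN_+(\psi)\big)+C\sum_j\big\||\phi(x_j)|Q_j\psi\big\|^2,\label{eq:a}\\
|\langle\psi',\cU[k]\psi\rangle|&\le C\|k\|_*\,\cM(\psi)^{1/2}\cM(\psi')^{1/2}.\label{eq:b}
\end{align}
In particular, $\|\zeta(\phi)\psi\|^2\le C\sup|\phi|^2(\|\psi\|^2+\cN_+(\psi))$. The same bounds hold for $N$ particles.
\end{lemma}
\begin{proof}
For \eqref{eq:a}, it suffices to treat each component of $\phi$. We have $\phi-\langle\phi\rangle=P\phi Q+Q\phi P+Q(\phi-\langle\phi\rangle)Q$. The second quantizations of the first two terms are $a^*(\ph_N)a(Q\ph_N\phi)$ and its adjoint. They give the first term on the right of \eqref{eq:a}. For the last term we use Cauchy--Schwarz in $j$.

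For \eqref{eq:b}, insert $P+Q$ in both variables on both sides of $k^\circ(x_2,x_3)$. Since $P_jk^\circ P_j=0$, three kinds of terms remain.
\begin{itemize}
\item The term with four $Q$'s is bounded through $\cV+\cN_+$, since $|k^\circ|\le k_0(x_2-x_3)+C\|k\|_*$.
\item If each side carries a $Q$ and some $P$ occurs, we use $\|k^\circ P_j\|\le C\|k\|_*$ and $N\|Q_j\psi\|^2\le2\cN_+(\psi)$.
\item The sum of the terms $Q_jQ_lk^\circ P_jP_l/N$ is $a(\ph_N)^2/N$ times a pair creation operator, whose kernel has $L^2$ norm at most $C\|k\|_*$. It is bounded as a form by $C\|k\|_*(\cN_++1)$, and so is its adjoint.\qedhere
\end{itemize}
\end{proof}

We now complete the square. Let $e_1=\ph,e_2,\dots$ be a real orthonormal basis of eigenfunctions of $h$, ordered by their eigenvalues. They belong to $C_0(\bR^3)$. Let $\Pi=\Pi_L$ project onto the first $L\ge0$ of them, and put $e_0=\ph_N$. Fix an even $0\le\theta_1\in C_c^\infty$ with $\int\theta_1=1$ and $\hat\theta_1\ge0$. We take either $\theta=\theta_\ell=\ell^{-3}\theta_1(\cdot/\ell)$ or $\theta=0$.

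For fixed $\bx$, we decompose $u=\Psi(\cdot,\bx)$ by setting
\[
c_0=\langle\ph_N,u\rangle,\quad q=Qu,\quad w=\Pi q=\sum_{m=1}^Lc_me_m,\quad z=c_0\ph_N+w.
\]
The $c_m$ are symmetric functions of $\bx$ with $\cM(c_m)\le\cM(\Psi)$, and $N\int\|q\|^2d\bx=\cN_+(\Psi)$. For $0\le m,m'\le L$, we introduce the charges $t_m(y)=e_m\cdot(\gamma_N-g\theta)(\cdot-y)\in H^{-1}$ and the kernels
\[
\eta_m(\cdot,y)=Yt_m(y),\qquad K_{mm'}(y,y')=\langle t_m(y),Yt_{m'}(y')\rangle.
\]
These kernels are averages of translates of $Y$, multiplied by translates of the $e_m$. Translations are continuous in $L^{3/2}\cap L^2$, and the $e_m$ are uniformly continuous. Hence, in the norm $\|\cdot\|_*$ and for fixed $L$,
\begin{equation}\label{eq:ker}
\begin{aligned}
\theta=\theta_\ell:&\quad\eta_m\to0,\quad K_{mm'}\to0&&\text{as $N\to\infty$ and then $\ell\to0$},\\
\theta=0:&\quad\eta_m\to gY(x-y)e_m(y),\quad K_{mm'}\to g^2e_m(y)Y(y-y')e_{m'}(y')&&\text{as $N\to\infty$},
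\end{aligned}
\end{equation}
with $e_0$ read as $\ph$ in the limit. Finally, we set
\[
\Theta(x)=\sum_{m=0}^Lc_m\,\sigma(\eta_m(x,\cdot)),\qquad r=q+\Theta,\qquad S=\theta*\sigma.
\]
The function $r$ is the excited part of $u$ with its short scale correlations removed. Below, $v_j,f_j,\omega_j$ are the translates of $v,f_N,\omega_N$ by $x_j$.

\begin{lemma}\label{lm:id}
For real $\Psi$ in the form domain,
\begin{equation}\label{eq:id}
\cE(\Psi)=N\int\Big\{\cB+\cP+\cC-\int W_N(q-w)^2\Big\}d\bx-\sum_{m,m'}\langle c_m,\cU[K_{mm'}]c_{m'}\rangle+\cR,
\end{equation}
where
\begin{align*}
\cB&=\|r\|_{H^1}^2+\int Z_Nq^2,\qquad\cC=2g\int zSq-\sigma(\gamma_N*w^2)-\sigma(W_N)\|q\|^2,\\
\cP&=\frac12\sum_{j\ge2}\int v_j(u-zf_j)^2+\frac{\nu(d')}N\geq 0,\\
d'(y)&=\frac12\iint Y(s-s')\big(z(y+s)-z(y+s')\big)^2\gamma_N(ds)\gamma_N(ds').
\end{align*}
We have $|\cR|\le C_{L,\theta}\|\Psi\|^2$. If $\theta=0$ and $\|\Psi\|^2+\cN_+(\Psi)$ stays bounded, then $\cR=c_*\|\Psi\|^2+o(1)$, with
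\[
c_*=\Big(\frac{g^2}{4\pi}-g\Big)\|\rho\|^2+g^2\langle\ph^3,Y\ph^3\rangle.
\]
\end{lemma}
\begin{proof}
By symmetry and $h_N\ph_N=0$,
\[
\frac{\cE(\Psi)}N=\int\Big\{\langle q,h_Nq\rangle+\frac12\sum_j\int v_ju^2-\int W_Nu^2-\frac Nn\sigma(W_N)\|u\|^2\Big\}d\bx.
\]
Expanding the square and using \eqref{eq:EL}, we get
\[
\frac12\sum_j\int v_j\big[u^2-(u-zf_j)^2\big]=\nu\big(\gamma_N*(2zu-z^2)\big)+\nu\big((\omega_N\gamma_N)*z^2\big).
\]
We have $2zu-z^2=u^2-(q-w)^2=2zq+c_0^2\rho_N-w^2$. With $t=\sum_mc_mt_m$, the first term on the right is therefore
\[
\frac nN\int W_N\big(u^2-(q-w)^2\big)+c_0^2\sigma(W_N)-\sigma(\gamma_N*w^2)+2g\int zSq+2\langle\sigma(t),q\rangle.
\]
Since $\Theta=Y\sigma(t)$, we find, separating off the diagonal in $\|\sigma(t)\|_{H^{-1}}^2$,
\[
\|q\|_{H^1}^2+2\langle\sigma(t),q\rangle=\|r\|_{H^1}^2-\frac1N\sum_{m,m'}c_mc_{m'}\cU[K_{mm'}]-\frac1N\nu\big(\|t-\langle t\rangle\|_{H^{-1}}^2\big).
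\]
The two diagonal contributions cancel to leading order. Indeed, $N\omega_N=G*\gamma_N$ gives $N(\omega_N\gamma_N)*z^2-\|t-\langle t\rangle\|_{H^{-1}}^2=d'+d$, where
\[
d(y)=\iint(G-Y)(s-s')z(y+s)^2\gamma_N(ds)\gamma_N(ds')+\|z\gamma_N(\cdot-y)\|_{H^{-1}}^2-\|t(y)-\langle t\rangle\|_{H^{-1}}^2.
\]
This proves \eqref{eq:id} with
\[
\cR=\int\Big\{\nu(d)-\int W_N\big(u^2-(q-w)^2\big)-\frac Nn\sigma(W_N)\|u\|^2\Big\}d\bx.
\]
Now $0\le G-Y\le1/(4\pi)$, and $t(y)-\langle t\rangle$ differs from $z\gamma_N(\cdot-y)$ by a bounded function with bounded integral. So $d=\sum c_mc_{m'}d_{mm'}$ with uniformly bounded $d_{mm'}$, which gives the bound on $\cR$.

For $\theta=0$ we have $\langle t_0\rangle=\ph_NW_N$, and $\langle d_{00}\rangle\to\frac{g^2}{4\pi}\|\rho\|^2+g^2\langle\ph^3,Y\ph^3\rangle$. If $\cN_+(\Psi)$ is bounded, all terms of $\cR$ containing $q$ tend to zero, and by \eqref{eq:a} so do those containing $\sigma$.
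\end{proof}

With $T(r,q)=\|r\|_{H^1}^2+\int\Ve q^2$ and $\cT=N\int T(r,q)\,d\bx$, the identity leads to the following lower bound.

\begin{prop}\label{pr:low}
Let $0\le\lambda<\lambda_*$. There is $c>0$ such that, for $L\ge L_0$, $\theta=\theta_\ell$ with $\ell\le\ell_0(L)$, and $N\ge N_0(L,\ell)$,
\[
\cE(\Psi)\ge\lambda\cN_+(\Psi)+c\big(\cT+\cV(\Psi)\big)+gN\int\langle\bar\sigma,\theta*\bar\sigma\rangle\Psi^2-gN\iint S(q-w)^2dx\,d\bx-C_{L,\ell}\|\Psi\|^2.
\]
\end{prop}

To describe the limit $N\to\infty$, we use the excitation map $U_N$ of \cite{LNSS}. It sends $\sum_k\xi^{(k)}\otimes_s\ph_N^{\otimes(N-k)}$, with $\xi^{(k)}\in(\{\ph_N\}^\perp)^{\otimes_sk}$, isometrically to the vector $(\xi^{(k)})_k$ in the Fock space over $L^2(\bR^3)$. Let $U_n$ be the same map for $n$ particles, and let $\cN$ be the number operator. Then
\begin{equation}\label{eq:U}
\begin{gathered}
\sqrt N\,U_nq(x,\cdot)=a_xU_N\Psi,\qquad U_nc_0=\sqrt{1-\cN/N}\,U_N\Psi,\\
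U_n\zeta(\phi)U_n^*=\Big[a^*(Q\ph_N\phi)\sqrt{\tfrac{n-\cN}N}+\text{h.c.}\Big]+N^{-1/2}d\Gamma\big(Q(\phi-\langle\phi\rangle)Q\big).
\end{gathered}
\end{equation}
We suppress these maps when we speak of convergence.

Let $\cF$ be the Fock space over $\fh$, with vacuum $\Omega$. Put $Q_\infty=1-|\ph\rangle\langle\ph|$ and $X(\psi)=a(Q_\infty\psi)+a^*(Q_\infty\psi)$ for real $\psi$. For a real Hilbert--Schmidt operator $B$, we write
\[
BX\xi=\sum_{m\ge2}Be_m\otimes X(e_m)\xi,\qquad \wick{B}=\sum_{m,m'\ge2}\langle e_m,Be_{m'}\rangle\,{:}X(e_m)X(e_{m'}){:},
\]
where the colons denote normal ordering. These are bounded by $C\|B\|_{\rm HS}$ relative to $(\cN+1)^{1/2}$ and $\cN+1$, respectively. We write $a\xi$ for the function $x\mapsto a_x\xi$. The limit of $\cE$ is the form
\begin{equation}\label{eq:Q}
\cQ(\xi)=\|(a+gY\rho X)\xi\|_{H^1}^2+\int Z(x)\|a_x\xi\|^2dx-g^2\big\langle\xi,\wick{\rho Y\rho}\,\xi\big\rangle+c_*\|\xi\|^2.
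\end{equation}
Its domain consists of the $\xi\in D(\cN^{1/2})\subset\cF$ for which the first two terms are finite.

\begin{prop}\label{pr:liminf}
Let $\Psi_N$ be real and normalized, with $\cE(\Psi_N)\le C$ and $\|\bar\zeta(\phi)^2\Psi_N\|\le C_\phi$ for all $\phi\in C_c^\infty$. Then $\xi_N=U_N\Psi_N$ is precompact. If $\xi_N\to\xi$ along a subsequence, then $\xi\in D(\cQ)$ and, along this subsequence,
\[
\liminf\Big[\cE(\Psi_N)-\frac{\lambda_*}2\|a\xi_N-a\xi\|^2\Big]\ge\cQ(\xi).
\]
\end{prop}

For $\delta>0$, let $Y_\delta(x)=e^{-|x|/\delta}G(x)$ and $\kappa_J=gQ_\infty\ph Y_\delta\ph Q_\infty$. This is a non-negative Hilbert--Schmidt operator.

\begin{prop}\label{pr:up}
Fix $\delta>0$ small enough. There are symmetric functions $J=J_N$ on $\bR^{3N}$ and a positive multiple $\xi_J$ of $\exp(-\frac12\wick{\kappa_J})\Omega$ with the following property. For real $\Gamma\in C_b^2(\bR^p)$ and $\phi_1,\dots,\phi_p\in C_c^\infty(\bR^3)$, set
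\begin{equation}\label{eq:trial}
\Psi_N=\Gamma\big(\bar\zeta(\phi_1),\dots,\bar\zeta(\phi_p)\big)J\ph_N^{\otimes N},\qquad\xi=\Gamma\big(X(\ph\phi_1),\dots,X(\ph\phi_p)\big)\xi_J.
\end{equation}
Then $\xi\in D(\cQ)$, $U_N\Psi_N\to\xi$ and $\cE(\Psi_N)\to\cQ(\xi)$.
\end{prop}

\begin{prop}\label{pr:Q}
The form $\cQ$ is closed and bounded below, and the vectors $\xi$ in \eqref{eq:trial} span a core. Its operator has compact resolvent and eigenvalues $E_{\rm Bog}+\Sigma_k$. The normalized ground state $\xi_0$ satisfies $\langle\xi_0,\cN\xi_0\rangle=\frac14\tr(A+A^{-1}-2)$.
\end{prop}

These propositions are proved in Sections~\ref{sec:low}--\ref{sec:Q}. The proofs of Propositions~\ref{pr:liminf} and \ref{pr:Q} use Theorem~\ref{thm:1}, which rests only on Propositions~\ref{pr:low} and \ref{pr:up}.

\section{Proof of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
The upper bound is Proposition~\ref{pr:up} with $\Gamma=1$. For the lower bound, put $\cE_\lambda=\cE-\lambda\cN_+$. We localize in the empirical measure $\bar\nu$.

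Consider the positive measures on $\bR^3$ of mass at most one, with the metric $\sum_k2^{-k}|\nu'(\phi_k)-\nu''(\phi_k)|$. Here the $\phi_k\in C_c^\infty$ have $C^1$ norm at most one and span a dense subspace of $C_0$. This space is compact. If $\nu'$ tends to a probability measure $\nu_0$, no mass escapes, so $\theta*\nu'\to\theta*\nu_0$ uniformly. We claim that every $\nu_0$ has a neighbourhood $\mathcal O$ such that, for large $N$,
\begin{equation}\label{eq:loc}
\cE_\lambda(\Psi)\ge-C\|\Psi\|^2\qquad\text{if $\Psi$ is supported in }\{\bar\nu\in\mathcal O\}.
\end{equation}

Let first $\nu_0=\rho$. Apply Proposition~\ref{pr:low} with some $\lambda'\in(\lambda,\lambda_*)$ and fixed $L,\ell$. Since $S=\theta*\bar\sigma+O(1/N)$, we can choose $\mathcal O$ so that $g\|S\|_\infty\le\lambda'-\lambda$ on the support of $\Psi$. As $\hat\theta\ge0$ and $\|q-w\|\le\|q\|$, we obtain \eqref{eq:loc}.

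Let now $\nu_0\ne\rho$, and suppose that the claim fails. Then, along a subsequence, there are normalized $\Psi_N$ with $\cE_\lambda(\Psi_N)<0$ on whose supports $\bar\nu\to\nu_0$ uniformly. For these states $\int(\|\nabla u\|^2+\int\Ve u^2)d\bx\le C$. The densities $\int u^2d\bx$ are therefore tight and bounded in $L^2$. They converge weakly to $\nu_0$, so $\nu_0$ is a probability density in $L^2$. Consequently $S\to\theta*(\nu_0-\rho)$ uniformly.

Let $\lambda_{L+1}$ be the eigenvalue of $e_{L+1}$. The inequality $\|\psi\|_4^2\le C\|\psi\|^{1/2}\|\nabla\psi\|^{3/2}$ gives
\[
\int\|q-w\|_4^2\,d\bx\le C\lambda_{L+1}^{-1/4}\int\langle q,hq\rangle\,d\bx\le C\lambda_{L+1}^{-1/4}.
\]
We divide the bound of Proposition~\ref{pr:low} by $N$ and let $N\to\infty$. This yields
\[
\big\langle\nu_0-\rho,\theta_\ell*(\nu_0-\rho)\big\rangle\le C\lambda_{L+1}^{-1/4}\|\nu_0-\rho\|.
\]
Letting $\ell\to0$ and then $L\to\infty$ gives $\nu_0=\rho$, a contradiction. This proves \eqref{eq:loc}.

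Choose a finite cover by such neighbourhoods, and a subordinate Lipschitz partition $\sum_i\chi_i(\bar\nu)^2=1$. As a function of one particle, $\chi_i(\bar\nu)$ has gradient and oscillation $O(1/N)$. The IMS error for the kinetic energy is thus $O(1/N)$. The same is true for $\cN_+$, because $P_1-\sum_i\chi_iP_1\chi_i$ has the kernel
\[
\frac12\ph_N(x)\ph_N(x')\sum_i\big(\chi_i(x,\bx)-\chi_i(x',\bx)\big)^2\le CN^{-2}\ph_N(x)\ph_N(x').
\]
Hence $\cE_\lambda(\Psi)\ge\sum_i\cE_\lambda(\chi_i\Psi)-CN^{-1}\|\Psi\|^2$, and \eqref{eq:main} follows.

Finally, let $\lambda>\lambda_*$. Since $\ph C_c^\infty$ is a form core for $h$, there is a real $\phi\in C_c^\infty$ with $\int\rho|\nabla\phi|^2<\lambda\operatorname{Var}_\rho(\phi)$. Multiply a real ground state by $\exp(i\tau\sum_j\phi(x_j))$. By \eqref{eq:main}, the ground state condenses in $\ph$. So the new state satisfies
\[
\frac{\cE_\lambda}N\to\tau^2\int\rho|\nabla\phi|^2-\lambda\Big(1-\Big|\int\rho e^{i\tau\phi}\Big|^2\Big),
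\]
which is negative for small $\tau\neq0$.
\end{proof}

Since $|S|\le C_\ell$ for all configurations, Proposition~\ref{pr:low} and \eqref{eq:main} also give, for admissible $L$ and $\ell$,
\begin{equation}\label{eq:apriori}
\cM(\Psi)+\cT\le C_{L,\ell}\big(|\cE(\Psi)|+\|\Psi\|^2\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
The trial states \eqref{eq:trial} are linear in $\Gamma$. By polarization, Propositions~\ref{pr:up} and \ref{pr:Q} and the min-max principle give
\[
\limsup_{N\to\infty}\big(E_N^{(k)}-NE^\GP_N\big)\le E_{\rm Bog}+\Sigma_k.
\]

Let $\Psi_N^{(0)},\dots,\Psi_N^{(k)}$ be real orthonormal eigenfunctions, and let $\phi\in C_c^\infty$. The eigenvalue equation shows that
\[
\cE\big(\bar\zeta(\phi)\Psi_N^{(i)}\big)\le\big(E_N^{(i)}-NE^\GP_N\big)\|\bar\zeta(\phi)\Psi_N^{(i)}\|^2+\|\nabla\phi\|_\infty^2.
\]
This is bounded, by \eqref{eq:main} and \eqref{eq:a}. Applying these two estimates again, now to $\bar\zeta(\phi)\Psi_N^{(i)}$, we get $\|\bar\zeta(\phi)^2\Psi_N^{(i)}\|\le C_\phi$. So Proposition~\ref{pr:liminf} applies to all normalized real linear combinations of the $\Psi_N^{(i)}$. Along a subsequence, the $U_N\Psi_N^{(i)}$ converge to orthonormal vectors. On the unit sphere of their span, $\cQ\le\liminf(E_N^{(k)}-NE_N^\GP)$. The min-max principle gives the matching lower bound.

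For $k=0$, Proposition~\ref{pr:liminf} now shows that every limit $\xi$ is a ground state of $\cQ$ and that $a\xi_N\to a\xi$. Hence $\cN_+(\Psi_N^{(0)})\to\langle\xi_0,\cN\xi_0\rangle$. This number is positive because $A\ne1$.

If $\Psi_N$ is normalized with energy $E_N+o(1)$, let $\Psi_N'$ be its component orthogonal to $\Psi_N^{(0)}$. Since $\Sigma_1>0$, we have $\|\Psi_N'\|\to0$ and $\cE(\Psi_N')\to0$. By \eqref{eq:main}, $\cN_+(\Psi_N')\to0$, so $\cN_+(\Psi_N)$ has the same limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let
\begin{equation}\label{eq:tau}
\tau_N=N\int\min(1,|s|^2)\,\gamma_N(ds)=\frac2N\int_0^NR\,\gamma(|x|>R)\,dR\ \ge\ N\gamma(|x|>N).
\end{equation}
The two tail conditions are equivalent to $\tau_N=O(1)$ and $\tau_N\to0$, respectively. By Lemma~\ref{lm:GP}, $N(E^\GP-E_N^\GP)$ is comparable to $\tau_N$. This proves that they are necessary.

The same lemma shows that the square roots of the two excitation numbers of a normalized state differ by at most $\sqrt N\|\ph_N-\ph\|\le C\sqrt{\tau_N}$. So the conditions are also sufficient; for \eqref{eq:main} we start from a slightly larger $\lambda$.
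\end{proof}

\section{Analysis of the Lower Bound}\label{sec:low}

\subsection{Preliminary estimates}

\begin{lemma}\label{lm:one}
There are numbers $\delta_L\to0$ such that, for all $q\in L^2$ and $r\in H^1$,
\begin{equation}\label{eq:tight}
\|(1-\Pi_L)q\|^2\le\delta_LT(r,q)+2\|r-q\|^2.
\end{equation}
For $0\le\lambda<\lambda_*$ there are $c,C>0$ such that
\begin{equation}\label{eq:gap}
\|r\|_{H^1}^2+\int Zq^2\ge\lambda\|q\|^2+c\,T(r,q)-C\|r-q\|^2-C|\langle\ph,q\rangle|^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $\chi$ be a smooth cutoff to a large ball, and write $q=\chi r+(1-\chi)q+\chi(q-r)$. The second term is small relative to $T^{1/2}$, because $\Ve\to\infty$. For fixed $\chi$ we have $\langle\chi r,h\chi r\rangle\le CT$, so $(1-\Pi_L)\chi r$ is small for large $L$. This proves \eqref{eq:tight}.

Suppose that \eqref{eq:gap} fails for $(r_k,q_k)$ with $c=1/k$ and $C=k$. Normalize so that $T(r_k,q_k)+\|q_k\|^2=1$. Then $r_k-q_k\to0$ and $\langle\ph,q_k\rangle\to0$. By \eqref{eq:tight}, along a subsequence $q_k\to q\perp\ph$ in $L^2$, and $r_k\to q$ weakly in $H^1$. Lower semicontinuity gives $\langle q,hq\rangle\le\lambda\|q\|^2$, so $q=0$. Then the left side of \eqref{eq:gap} tends to $1$, while the right side is at most $o(1)$. This is a contradiction.
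\end{proof}

Summing over components, both bounds extend to functions with values in a Hilbert space. In the next lemma and the next subsection, $\theta=\theta_\ell$, and $o(1)$ refers to the limit $N\to\infty$ followed by $\ell\to0$, with $L$ fixed.

\begin{lemma}\label{lm:V}
We have
\[
N\int\|\Theta\|^2d\bx\le o(1)\big(\|\Psi\|^2+\cN_+(\Psi)\big),\qquad\cV(\Psi)\le C\cT+o(1)\cN_+(\Psi)+C_{L,\ell}\|\Psi\|^2,
\]
with $C$ independent of $L$ and $\ell$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eq:a} and \eqref{eq:ker}, since $\sup_y\|\eta_m(\cdot,y)\|\le\|\eta_m\|_*$.

For the second, fix $\varpi$ as in the definition of $\cV$. We must estimate $N\int\varpi(x-x_2)|Q_2q|^2$, where $q=r-\Theta$. By Sobolev's inequality in $x$, the contribution of $r$ is at most $C\cT$. In $\sqrt N\Theta=\sum_mc_m\zeta(\eta_m)$ we separate the term $j=2$ from the terms $j\ge3$.

Since $N^2\|\nabla\omega_N\|^2\le gN$, we have
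\[
\|\eta_m(\cdot,y)\|_6^2\le C\|t_m(y)\|_{H^{-1}}^2\le C_{L,\ell}N.
\]
Write $Q_2=1-P_2$ in the term $j=2$, which carries a factor $1/N$. The identity contributes at most $C_{L,\ell}\|c_m\|^2$, by H\"older's inequality in $x$. The projection $P_2$ contributes at most $C_LN^{-1}\|c_m\|^2$, because $\varpi*\rho_N\le C$.

The terms $j\ge3$ commute with $Q_2$. For fixed $x_2$, we apply \eqref{eq:a} to $Q_2c_m$ and to the $L^2(dx)$-valued function $\phi(y)=\varpi(\cdot-x_2)^{1/2}\eta_m(\cdot,y)$. By Young's inequality, $|\phi(y)|^2\le\varpi'(y-x_2)$ with $\|\varpi'\|_{3/2}\le2\|\eta_m\|_*^2$. So these terms contribute at most $C\|\eta_m\|_*^2\cM(c_m)\le o(1)\cM(\Psi)$.

We take the supremum over $\varpi$ and absorb $o(1)\cV(\Psi)$ on the left.
\end{proof}

\subsection{Proof of Proposition \ref{pr:low}}

We estimate the terms of \eqref{eq:id} and drop $\cP\geq0$. Apply \eqref{eq:gap} with some $\lambda'\in(\lambda,\lambda_*)$. We have $|\langle\ph,q\rangle|\le\|\ph-\ph_N\|\|q\|$ and $Z_N-Z\to0$. By \eqref{eq:tight} and Lemma~\ref{lm:V}, we obtain for large $L$
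\[
N\int\Big\{\cB-\int W_N(q-w)^2\Big\}d\bx\ge\lambda'\cN_+(\Psi)+\frac c2\cT-o(1)\cM(\Psi).
\]
By \eqref{eq:b} and \eqref{eq:ker}, the terms $\cU[K_{mm'}]$ are bounded by $o(1)\cM(\Psi)$.

Using $2zq=u^2-c_0^2\rho_N+w^2-(q-w)^2$ and $c_0^2=\|u\|^2-\|q\|^2$, we write
\[
\cC=g\int\big(S-\langle S\rangle\big)u^2-g\int S(q-w)^2+\sigma\Big((g\theta-\gamma_N)*\big(w^2+\|q\|^2\rho_N\big)\Big).
\]
The last term is $o(1)\|q\|^2$ for every configuration, by uniform continuity of the $e_m$. The first term is positive up to a diagonal contribution, as in Onsager's lemma. Indeed, by symmetry of $\Psi$,
\[
N\iint\big(S-\langle S\rangle\big)u^2=\int\frac1N\sum_{i\ne j}\theta^\circ(x_i,x_j)\Psi^2\ge N\int\langle\bar\sigma,\theta*\bar\sigma\rangle\Psi^2-4\|\theta\|_\infty\|\Psi\|^2.
\]
Finally, by Lemma~\ref{lm:V}, a fraction of $\cT$ controls $\cV(\Psi)$. The errors $o(1)\cM(\Psi)$ can then be absorbed.\qed

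\subsection{Proof of Proposition \ref{pr:liminf}}

By \eqref{eq:apriori}, $\cM(\Psi_N)$ is bounded. We apply \eqref{eq:tight} with the function $r$ belonging to the parameters $L_0$ and $\theta_\ell$. By \eqref{eq:apriori} and Lemma~\ref{lm:V}, and since $\ell$ can be taken arbitrarily small,
\begin{equation}\label{eq:tight2}
\lim_{L\to\infty}\limsup_{N\to\infty}\|(1-\Pi_L)a\xi_N\|=0.
\end{equation}
Together with the bound on $\langle\xi_N,\cN\xi_N\rangle$, this gives precompactness. Let $\xi_N\to\xi$. Since $\|a(\ph)\xi_N\|\to0$, we have $\xi\in\cF\cap D(\cN^{1/2})$.

We now use \eqref{eq:id} with $\theta=0$ and fixed $L$. By \eqref{eq:U}, $c_m\to\delta_{m0}\xi$ in norm. Let $\phi,\phi'\in C_c^\infty$. We have $|c_m|\le\|u\|$ and $|\zeta(\phi)-\bar\zeta(\phi)|\le CN^{-1/2}$, so by assumption $\zeta(\phi)\zeta(\phi')c_m$ is bounded. Testing \eqref{eq:U} against vectors with finitely many particles, we see that it converges weakly to $\delta_{m0}X(\ph\phi)X(\ph\phi')\xi$. Likewise $\zeta(\phi)c_m\to\delta_{m0}X(\ph\phi)\xi$ weakly. This last convergence is strong, because $\|\zeta(\phi)c_m\|^2=\langle c_m,\zeta(\phi)^2c_m\rangle$ converges. Moreover,
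\[
\cU[\phi\otimes\phi']=\zeta(\phi)\zeta(\phi')-\nu\big((\phi-\langle\phi\rangle)(\phi'-\langle\phi'\rangle)\big),
\]
and in the limit the second term produces the normal ordering.

The limits in \eqref{eq:ker} can be approximated in $\|\cdot\|_*$ by finite sums of products $\phi\otimes\phi'$. To see this, first replace $Y$ and the $e_m$ by continuous functions of compact support. Lemma~\ref{lm:bds} therefore gives
\[
\sqrt N\Theta\to gY\rho X\xi\quad\text{in norm},\qquad\sum_{m,m'}\langle c_m,\cU[K_{mm'}]c_{m'}\rangle\to g^2\big\langle\xi,\wick{\rho Y\rho}\,\xi\big\rangle.
\]
Next, for $\phi\in C_c^\infty$ and $\eps>0$, the inequality $|\sigma(\phi)|\le\eps+\eps^{-3}\sigma(\phi)^4$ gives
\[
N\int|\sigma(\phi)|\,\|q\|^2d\bx\le\eps\,\cN_+(\Psi_N)+C_\phi\eps^{-3}N^{-1}.
\]
By uniform approximation, $N\int\cC\,d\bx\to0$. Also $\cR\to c_*$ and $\cP\ge0$. By \eqref{eq:tight2}, the term with $W_N(q-w)^2$ vanishes as $N\to\infty$ and then $L\to\infty$.

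It remains to consider $\cB$. The identity shows that $N\int\cB\,d\bx$ is bounded, and hence so is $\cT$. Thus $\sqrt Nr\to(a+gY\rho X)\xi$ weakly in $H^1$, and $a\xi_N\to a\xi$ weakly in $L^2((1+\Ve)dx)$. In particular $\xi\in D(\cQ)$. We replace $Z_N$ by $Z$ and expand $\cB$ around these weak limits. The cross terms tend to zero. To the remainder we apply \eqref{eq:gap} with $\lambda=\lambda_*/2$. Its two error terms vanish, because $\sqrt N\Theta$ and $a(\ph)\xi_N$ converge in norm. Letting $L\to\infty$ completes the proof.\qed

\section{Analysis of the Trial States}\label{sec:up}

In this section we prove Proposition~\ref{pr:up}. Let $k_N=Y_\delta*\gamma_N$ and
\[
\alpha(x,y)=N\omega_N(x-y)-k_N^\circ(x,y),\qquad J=\prod_{i<j}f_N(x_i-x_j)\,e^{\alpha(x_i,x_j)/N}.
\]
Since $N\omega_N-k_N=(G-Y_\delta)*\gamma_N$, the function $\alpha$ and its gradient are bounded uniformly in $N$. The states \eqref{eq:trial} lie in the form domain, because $\int vf_N^2<\infty$.

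Let $J'$ and $J''$ be the same products over the particles $2,\dots,N$ and $4,\dots,N$, respectively. Then $J=F(x,\bx)J'$, with $0\le F\le C$, and $J'\le CJ''$. We regard the $x_j$ as independent points with law $\rho_N$, and write $\bE$ and $\bL^p$ for the expectation and the $L^p$ spaces. From $\omega=G*\gamma$ we get
\begin{equation}\label{eq:om}
\sup_x\big\langle(N\omega_N(x-\cdot))^{5/2}\big\rangle\le C,\qquad\omega\in L^{3,\infty}\cap L^\infty\subset L^5,\qquad\nabla\omega\in L^{3/2,\infty}\cap L^2\subset L^{5/3}.
\end{equation}
We also use the Marcinkiewicz--Zygmund inequality $\bE|\zeta(\phi)|^p\le C_p\langle|\phi|^p\rangle$, valid for $p\ge2$ and Hilbert space valued $\phi$.

\subsection{Preliminary estimates}

\begin{lemma}\label{lm:Lp}
If $\delta$ is small enough, then $J$, $J'$ and $J''$ are bounded in $\bL^{20}$.
\end{lemma}
\begin{proof}
From $1-\omega_N\le e^{-\omega_N}$ we get $J\le\exp(-N^{-1}\sum_{i<j}k_N^\circ(x_i,x_j))$. A uniformly random set $\mathcal I$ of indices separates each pair with probability $1/2$. By Jensen's inequality,
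\[
\bE J^{20}\le\max_{\mathcal I}\bE\exp\Big(-40\sum_{i\in\mathcal I}R(x_i)\Big),\qquad R(x)=\frac1N\sum_{j\notin\mathcal I}k_N^\circ(x,x_j).
\]
We have $\langle R\rangle=0$, and $R\ge-C$ uniformly in $\delta\le1$, since $k_N\ge0$. Hence $\langle e^{-40R}\rangle\le1+C\langle R^2\rangle$. Integrating over the points in $\mathcal I$ leaves at most $\bE\exp(CN\langle R^2\rangle)$.

Now $R$ is a sum of independent centered vectors in $L^2(\rho_N)$, each of norm at most $C\sqrt\delta/N$. So $\langle R^2\rangle^{1/2}$ has mean at most $C\sqrt{\delta/N}$. By McDiarmid's inequality, it exceeds its mean by $\tau$ with probability at most $e^{-cN\tau^2/\delta}$. The expectation is therefore bounded for small $\delta$. The proof for $J'$ and $J''$ is the same.
\end{proof}

We realize $\cF$ as the $L^2$ space of a Gaussian measure, with $\Omega=1$ and $X(\psi)$ acting by multiplication. Let $\Xi_N$ be symmetric random variables, possibly Hilbert space valued. We say that $\Xi_N$ \emph{tends to} $\Xi$ if the following holds. For each $\eps>0$ there are finitely many $\phi_i\in C_c^\infty$ and a bounded continuous function $\Gamma'$ such that the events
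\[
|\Xi-\Gamma'(X(\ph\phi_i))|>\eps\qquad\text{and}\qquad|\Xi_N-\Gamma'(\zeta(\phi_i))|>\eps
\]
have probability at most $\eps$, the second one for all large $N$. By the central limit theorem, this implies convergence in law, and the notion is stable under continuous operations.

If in addition $|\Xi_N|^2$ is uniformly integrable, then the excitation vector of $\Xi_N\ph_N^{\otimes n}$ converges to $\Xi$ in norm. Indeed, for polynomials in the $\zeta(\phi_i)$ this follows from \eqref{eq:U}. It extends to bounded continuous functions by polynomial approximation, since all moments converge, and then to $\Xi_N$ by uniform integrability. The same holds for $N$ particles.

We have $\bE|\zeta(\phi)|^2\le\langle|\phi|^2\rangle$ and $\bE\,\cU[k]^2\le2\|\ph_Nk\ph_N\|_{\rm HS}^2$. By approximation with finite sums of products, we get two rules (compare \cite{DM}):
\begin{itemize}
\item $\zeta(\phi_N)$ tends to $X(\psi)$ if $\ph_N\phi_N\to\psi$ in $L^2$;
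\item $\cU[k]$ tends to $\wick{B}$ if $\ph_Nk\ph_N\to B$ in the Hilbert--Schmidt norm.
\end{itemize}
With $\omega_{ij}=\omega_N(x_i-x_j)$, we write
\[
\log J'=-\frac12\cU[k_N]+\sum_{2\le i<j}\big(\log(1-\omega_{ij})+\omega_{ij}\big).
\]
By \eqref{eq:om}, $\max\omega_{ij}\to0$ in probability. Moreover $\sum\omega_{ij}^2$ converges in $\bL^1$ to a constant, by the law of large numbers, because $\ph_N(x)N\omega_N(x-y)\ph_N(y)$ converges in $L^2(\bR^6)$. So $J'$, and in the same way $J$, tends to a vector $\xi_J$ of the stated form. With Lemma~\ref{lm:Lp}, it follows that $U_N\Psi_N\to\xi$.

\subsection{Dependence on a single particle}

Let $\Phi=\Gamma(\bar\zeta(\phi_1),\dots,\bar\zeta(\phi_p))$, $I=F\Phi$ and $\bar I=\int\rho_NI\,dx$. Let $I^{(j)}$ be $I$ with the factor $f_j$ omitted, and define $I^{(2,3)}$ similarly. Then $|I^{(j)}-I|\le C\omega_j$. Set
\[
\Lambda(x)=\sum_i\partial_i\Gamma\cdot\big(\phi_i(x)-\langle\phi_i\rangle\big)-\Gamma\cdot\zeta\big(k_N^\circ(x,\cdot)\big),
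\]
where $\Gamma$ and $\partial_i\Gamma$ are evaluated at the $\zeta(\phi_i)$. In this definition, all sums over particles are restricted to $j\ge4$. By \eqref{eq:om}, $\Lambda(x)$ is bounded in $\bL^{5/2}$, uniformly in $x$.

\begin{lemma}\label{lm:cav}
Uniformly in $x,x_2,x_3$, we have $\sqrt N(I^{(2,3)}-\bar I)-\Lambda\to0$ in $\bL^{5/2}$, as a function of $x_4,\dots,x_N$. Moreover, uniformly in $x$, we have $\sqrt N(I-\bar I)-\Lambda\to0$ in $\bL^{5/2}$. The function $D_N(x)=N\bE[(I-\bar I)^2J'^2]$ is uniformly bounded, and
\begin{equation}\label{eq:cond}
N\bE\big[(I^{(2)}-\bar I)^2J'^2\,\big|\,x_2\big]=D_N(x)+o(1)\qquad\text{uniformly in }x,x_2.
\end{equation}
\end{lemma}
\begin{proof}
Let $F''$ be the part of $F$ involving $j\ge4$, and let $R=N^{-1}\sum_{j\ge4}k_N^\circ(x,x_j)\ge-C$. Since $|\prod(1-\omega_j)-e^{-\sum\omega_j}|\le\sum\omega_j^2$, we have
\[
|F''-1+R|\le C\Big(R^2+\sum_{j\ge4}\omega_j^2\Big).
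\]
By \eqref{eq:om}, $\langle\omega_N(x-\cdot)^2\rangle\le CN^{-2}$ and $\langle\omega_N(x-\cdot)^5\rangle\le CN^{-3}$. Rosenthal's inequality shows that the right side is $O(N^{-4/5})$ in $\bL^{5/2}$.

Let $\Phi_0$ be the value of $\Gamma$ at the $\zeta(\phi_i)$, with sums over all $j\ge2$. A Taylor expansion of $\Phi$ in the contribution of $x$ now gives
\[
I^{(2,3)}=\Phi_0+N^{-1/2}\Lambda+o(N^{-1/2})\qquad\text{in }\bL^{5/2}.
\]
We have $\int\rho_N\Lambda\,dx=0$ and $\int\rho_N|I-I^{(2,3)}|dx\le C/N$. Hence $\bar I=\Phi_0+o(N^{-1/2})$, which proves the first claim.

Restoring the factor $f_2$ or $f_3$ changes $\sqrt NI^{(2,3)}$ by $O(N^{-1/2})$ in $\bL^{5/2}$, once the corresponding point is integrated. This proves the second claim.

Finally, the expansion of $F''$ shows that the bounded ratio $J'/J''$ tends to $1$ in probability, uniformly in $x_2$. By H\"older's inequality and Lemma~\ref{lm:Lp}, both sides of \eqref{eq:cond} equal $\bE[\Lambda^2J''^2]+o(1)$.
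\end{proof}

\subsection{Proof of Proposition \ref{pr:up}}

We use \eqref{eq:id} with $L=0$ and $\theta=0$. Omitting the factor $\ph_N^{\otimes n}$, we have
\[
c_0=\bar IJ',\quad q=\ph_N(I-\bar I)J',\quad\sqrt N\Theta=\bar IJ'\zeta(\eta_0),\quad u-zf_j=\ph_Nf_j(I^{(j)}-\bar I)J'.
\]
Lemmas~\ref{lm:Lp} and \ref{lm:cav} and H\"older's inequality supply the uniform integrability needed below. We find that $\sqrt Nq\to a\xi$ in $L^2((1+\Ve)dx)$ and that $\sqrt N\Theta\to gY\rho X\xi$ in $L^2$. Similarly,
\[
\langle c_0,\cU[K_{00}]c_0\rangle\to g^2\big\langle\xi,\wick{\rho Y\rho}\,\xi\big\rangle,\qquad N\bE\,\cC\to0,\qquad\cR\to c_*\|\xi\|^2.
\]
Since $\bE[c_0^2\,|\,x_2]\le C$, we also have
\[
\bE\,\nu(d')\le C\|\nabla\ph_N\|^2\iint Y(s-s')|s-s'|^2\gamma_N(ds)\gamma_N(ds')\to0.
\]
It remains to show that
\begin{equation}\label{eq:goal}
N\bE\Big[\|\nabla r\|^2+\frac12\sum_j\int v_j(u-zf_j)^2-\int W_Nq^2\Big]\to\|\nabla(a+gY\rho X)\xi\|^2.
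\end{equation}

We split $N\nabla\omega_N=\mathsf b+\mathsf s$, where $\mathsf b$ is the part on which $|N\nabla\omega_N|\le N^{1/5}$. By \eqref{eq:om} and scaling,
\[
\|\mathsf s\|_1\le CN^{-1/10},\qquad\|\mathsf s\|_{5/3}\le CN^{1/5}.
\]
Differentiating $F$, and writing $\mathsf b_j,\mathsf s_j$ for the translates by $x_j$, we obtain
\begin{multline*}
\sqrt N\Phi\nabla F+\bar I\,\zeta\big(\nabla_xk_N^\circ(x,\cdot)\big)=-N^{-1/2}\sum_j\mathsf s_j(I^{(j)}-\bar I)\\
-N^{-1/2}\sum_j\mathsf b_j(I^{(j)}-I)-\sqrt N(I-\bar I)\,\nu\big(\mathsf b(x-\cdot)-\nabla_x\alpha(x,\cdot)\big).
\end{multline*}
The second term on the right is at most $CN^{-3/10}\sum_j\omega_j$, and so tends to zero in $\bL^{5/2}$. In the third term, the argument of $\nu$ has mean $-\langle\mathsf s(x-\cdot)\rangle=O(N^{-1/10})$ and size $O(N^{1/5})$. So this factor tends to zero in every $\bL^p$, $p<\infty$. Both statements are uniform in $x$. Therefore, up to an error that vanishes in norm, $\sqrt N\nabla r=J'(\mathsf A_N-\mathsf B_N)$, with
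\begin{align*}
\mathsf A_N&=\sqrt N(I-\bar I)\nabla\ph_N+\ph_NF\sqrt N\nabla_x\Phi+\bar I\,\zeta(\beta_N(x,\cdot)),\\
\mathsf B_N&=N^{-1/2}\ph_N\sum_j\mathsf s_j(I^{(j)}-\bar I).
\end{align*}
Here $\beta_N(x,y)=\nabla_x\eta_0(x,y)-\ph_N(x)\nabla k_N(x-y)$. This kernel is the convolution in $y$ of $\gamma_N$ with
\begin{equation}\label{eq:beta}
\nabla Y(x-y)\big(\ph_N(y)-\ph_N(x)\big)+\ph_N(x)\nabla(Y-Y_\delta)(x-y).
\end{equation}
We have $\nabla(Y-Y_\delta)\in L^2$ and $\|\psi(\cdot+s)-\psi\|_{5/2}^2\le C|s|^{8/5}\|\nabla\psi\|^{8/5}\|\psi\|_\infty^{2/5}$. Moreover $|\nabla Y(s)|^2|s|^{8/5}$ is integrable. By Minkowski's inequality, \eqref{eq:beta} converges in $L^{5/2}(dy;L^2(dx))$, and hence so does $\beta_N$. Since $\sqrt N\nabla_x\Phi=\sum_i\partial_i\Gamma\,\nabla\phi_i(x)$, we conclude that $J'\mathsf A_N$ converges in norm.

We turn to $\|J'\mathsf B_N\|^2$. By Lemma~\ref{lm:cav},
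\[
N\bE\big[|I^{(2)}-\bar I||I^{(3)}-\bar I|J'^2\,\big|\,x_2,x_3\big]\le C(1+\sqrt N\omega_2)(1+\sqrt N\omega_3).
\]
The terms with two different indices thus contribute at most
\[
C\sup_x\big\langle|\mathsf s|(x-\cdot)\big(1+\sqrt N\omega_N(x-\cdot)\big)\big\rangle^2\le C\big(N^{-1/10}+N^{1/5-1/2}\big)^2\to0.
\]
For the diagonal terms and for the potential we use \eqref{eq:cond}. This gives
\[
\|J'\mathsf B_N\|^2+\frac N2\bE\sum_j\int v_j(u-zf_j)^2=\int\rho_N(\mathsf m_N*\rho_N)D_N+o(1),\qquad\mathsf m_N=\frac{|\mathsf s|^2}N+\frac N2vf_N^2.
\]
By \eqref{eq:scat}, $\mathsf m_N$ concentrates at the origin and its mass tends to $g$. So $\mathsf m_N*\rho_N-W_N\to0$ uniformly. As $\rho_ND_N=N\bE q^2$, this contribution cancels the last term on the left of \eqref{eq:goal}.

Finally, $J'\mathsf B_N$ is bounded in norm, and $\bE|J'\mathsf B_N(x)|\le C\ph_N(x)\|\mathsf s\|_1$. Testing against a function of $x$ times a bounded function of the $\zeta(\phi_i)$, we see that it tends to zero weakly. Hence the limit of $J'\mathsf A_N$ is $\nabla(a+gY\rho X)\xi$, and the cross term vanishes. This proves \eqref{eq:goal}, and also that $\xi\in D(\cQ)$.\qed

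\section{Analysis of $\cQ$}\label{sec:Q}

In this section we prove Proposition~\ref{pr:Q}. We use Shale's theorem \cite{S} in the following form. If $\kappa\ge0$ is a real Hilbert--Schmidt operator on $\fh$, then
\[
\tilde a=(1+2\kappa)^{-1/2}(a+\kappa X)
\]
is unitarily equivalent to $a$, and its number operator is comparable to $\cN$ up to constants.

\subsection{Domain and core}

By the bound on \eqref{eq:beta} and $\int\Ve\rho<\infty$, the operator $gY\rho-\kappa_J$ is Hilbert--Schmidt from $\fh$ to $H^1$, and $\Ve^{1/2}\kappa_J$ is Hilbert--Schmidt. Hence, for large $C$, the form $\cQ+C(\cN+1)$ has the same domain as, and is comparable to,
\[
\|\xi\|_J^2=\|h^{1/2}(a+\kappa_JX)\xi\|^2+\|\xi\|^2.
\]
Let $A_J=1+2\kappa_J$. In terms of the fields $\tilde a$ for $\kappa=\kappa_J$, this is the form of $1+d\Gamma(A_J^{1/2}hA_J^{1/2})$. That operator has compact resolvent. Its vacuum is $\xi_J$, because $a$ acts as the derivative in the Gaussian representation.

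We have $X(\psi)=(\tilde a+\tilde a^*)(A_J^{-1/2}\psi)$ for $\psi\in\fh$, and $\ph C_c^\infty$ is a form core for $h$. So polynomials in the $X(\ph\phi)$, applied to $\xi_J$, form a core for $\|\cdot\|_J$. Since
\[
(a+\kappa_JX)\,\Gamma\xi_J=\sum_i(Q_\infty\ph\phi_i)\otimes\partial_i\Gamma\,\xi_J,
\]
we can cut off the polynomials. Thus the vectors $\xi$ in \eqref{eq:trial} span a core as well.

On this core, Theorem~\ref{thm:1} and Proposition~\ref{pr:up} give $\cQ\ge\frac12\lambda_*\cN-C$. This bound extends to the whole domain. Hence $\cQ+C$ is comparable to $\|\cdot\|_J^2$. So $\cQ$ is closed, and its operator has compact resolvent.

\subsection{Diagonalization}

For complex $\psi\in D(h)\cap\fh$, the Weyl operator $\cW(\psi)=\exp(a^*(\psi)-a(\psi))$ shifts $a$ by $\psi$ and $X$ by $2\Re\psi$. It therefore preserves $D(\cQ)$. Inserting the shifts in \eqref{eq:Q}, the terms with $\rho Y\rho$ cancel, and we find
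\[
\cQ(\cW(\psi)\xi)=\cQ(\xi)+\big\langle\xi,\big(a(L\psi)+a^*(L\psi)\big)\xi\big\rangle+\Re\langle\psi,L\psi\rangle\|\xi\|^2,
\]
where $L\psi=h\psi+4gQ_\infty\rho\Re\psi$.

Let $\xi,\xi'$ be eigenvectors with eigenvalues $\lambda,\lambda'$. The polarized identity, applied to $\cW(-\tau\psi)\xi'$ and $\xi$, gives
\[
(\lambda'-\lambda)\langle\xi',\cW(\tau\psi)\xi\rangle=\tau\big\langle\cW(-\tau\psi)\xi',\big(a(L\psi)+a^*(L\psi)\big)\xi\big\rangle+O(\tau^2).
\]
We differentiate at $\tau=0$, for real and for imaginary $\psi$. With $X'(\psi)=a^*(\psi)-a(\psi)$, we obtain for real $\psi\in D(h)\cap\fh$
\begin{equation}\label{eq:comm}
\begin{split}
(\lambda'-\lambda)\langle\xi',X'(\psi)\xi\rangle&=\langle\xi',X((h+4g\rho)\psi)\xi\rangle,\\
(\lambda'-\lambda)\langle\xi',X(\psi)\xi\rangle&=\langle\xi',X'(h\psi)\xi\rangle.
\end{split}
\end{equation}

From $h^2\le E^2\le(h+C)^2$ we get $h\le E\le h+C$, and so $1\le A\le C$. Let $\chi_j$ be a real orthonormal basis with $E\chi_j=\eps_j\chi_j$, and put $p_j=\eps_j^{-1/2}h^{1/2}\chi_j$. Then
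\[
hAp_j=\eps_jp_j,\qquad Q_\infty(h+4g\rho)p_j=\eps_jAp_j.
\]
In particular $p_j,Ap_j\in D(h)$. The vectors $A^{1/2}p_j$ form an orthonormal basis of $\fh$. With $\kappa=(A-1)/2$, the operators
\[
B_j=\tfrac12\big(X(Ap_j)-X'(p_j)\big)=a(p_j)+X(\kappa p_j)
\]
thus satisfy the canonical commutation relations. By \eqref{eq:comm}, $B_j$ lowers the eigenvalue of an eigenvector by $\eps_j$, and $B_j^*$ raises it by $\eps_j$.

A normalized ground state $\xi_0$ is therefore annihilated by all $B_j$. Since $X(Ap_j)=B_j+B_j^*$, we get $\|X(\psi)\xi_0\|^2=\langle\psi,A^{-1}\psi\rangle$ and $a(\psi)\xi_0=-X(\kappa\psi)\xi_0$ for real $\psi\in\fh$. Summing over a basis,
\[
\infty>\langle\xi_0,\cN\xi_0\rangle=\tr\kappa A^{-1}\kappa=\frac14\tr(A+A^{-1}-2).
\]
So $\kappa$ is Hilbert--Schmidt. By Shale's theorem, the eigenvectors $\prod_j(B_j^*)^{n_j}\xi_0$ form an orthogonal basis of $\cF$. The eigenvalues are thus $E_{\rm Bog}+\Sigma_k$, where $E_{\rm Bog}=\cQ(\xi_0)$. Inserting $a\xi_0=-\kappa X\xi_0$ in \eqref{eq:Q} gives
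\begin{equation}\label{eq:Ebog}
\begin{split}
E_{\rm Bog}={}&\big\|(1-\Delta)^{1/2}(gY\rho-\kappa)A^{-1/2}\big\|_{\rm HS}^2+\tr\big(A^{-1/2}\kappa Z\kappa A^{-1/2}\big)\\
&+g^2\tr\big(\rho Y\rho\,(1-A^{-1})\big)+c_*.
\end{split}
\end{equation}
The traces and the Hilbert--Schmidt norm are taken over $\fh$. Each term is finite because $\xi_0\in D(\cQ)$.\qed

\appendix
\section{Properties of the Scattering Solution and of the Gross--Pitaevskii Functionals}\label{app}

The functional in \eqref{eq:scat} is strictly convex and lower semicontinuous. So it has a unique minimizer $\omega$, which is even, and truncation shows that $0\le\omega\le1$. For $0\le\phi\in C_c^\infty$ and $\tau>0$, the competitor $\min(\omega+\tau\phi,1)$ has no larger potential energy. Hence $\int\nabla\omega\cdot\nabla\phi\ge0$. Thus $\gamma=-\Delta\omega$ is a positive measure of finite Coulomb energy, and $\omega=G*\gamma$. Functions in $H^1_{\rm loc}$ are integrated against $\gamma$ through their quasi-continuous representatives.

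Let $\psi\in H^1_{\rm loc}$ with $\int V\psi^2<\infty$, and let $\phi\in C_c^\infty$. Varying $\omega$ in the direction $\phi\psi$ gives $\frac12\int Vf\phi\psi=\int\phi\psi\,d\gamma$. After scaling, this is \eqref{eq:EL}. The choice $\psi=f$, together with $\int\omega\,d\gamma=\|\nabla\omega\|^2$, shows that $\gamma(\bR^3)=g$.

\begin{lemma}\label{lm:GP}
The minimizers $\ph_N$ exist, and $\ph_N\to\ph$ in $C_0(\bR^3)$ and in the form norm of $h$. With $\tau_N$ as in \eqref{eq:tau},
\[
c\,\tau_N\le N(E^\GP-E_N^\GP)\le C\tau_N,\qquad N\|\ph_N-\ph\|^2\le C\tau_N.
\]
\end{lemma}
\begin{proof}
Existence follows from the compact embedding of the form domain in $L^2\cap L^4$. Since $\gamma_N$ is even, for real $\psi$ we have
\begin{equation}\label{eq:diff}
\cE_\GP(\psi)-\cE_{\GP,N}(\psi)=\frac12\int\|\psi^2(\cdot+s)-\psi^2\|^2\,\gamma_N(ds).
\end{equation}
The function $s\mapsto\|\rho(\cdot+s)-\rho\|^2$ is positive away from $0$, has a non-degenerate quadratic minimum at $0$, and has a positive limit at infinity. So it is at least $c\min(1,|s|^2)$. Taking $\psi=\ph$ gives $E^\GP-E_N^\GP\ge c\tau_N/N$.

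In particular, $\ph_N$ is bounded in the form norm, and $h_N\ph_N=0$ implies $-\Delta\ph_N\le C\ph_N$. The subsolution estimate $\ph_N(x)\le C\|\ph_N\|_{L^2(B_1(x))}$ shows that the $\ph_N$ are uniformly bounded and uniformly small at infinity. Then $\Delta\ph_N$ is locally uniformly bounded, so the $\ph_N$ are locally bounded in $C^1$ and precompact in $C_0$. With Kato's inequality, the same argument shows that the eigenfunctions of $h$ lie in $C_0\cap C^1$. As $\ph\in C^1$ is positive, $\ph C_c^\infty$ is a form core for $h$.

Since $\rho_N$ is bounded in $H^1$, the right side of \eqref{eq:diff} is at most $C\tau_N/N$ for $\psi=\ph_N$. For normalized $\psi$ we have $\cE_\GP(\psi)-E^\GP=\langle\psi,h\psi\rangle+g\||\psi|^2-\rho\|^2$. Therefore
\[
\langle\ph_N,h\ph_N\rangle+E^\GP-E_N^\GP\le C\tau_N/N\to0.
\]
Together with the gap of $h$ and $\langle\ph,\ph_N\rangle\ge0$, this proves the remaining claims.
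\end{proof}

\end{document}
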